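\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\Sw}{\mathsf S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Porter--Thomas law at logarithmic depth]{The Porter--Thomas law for random quantum circuits of logarithmic depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the output amplitudes of a circuit with independent Haar distributed two-qubit gates are asymptotically complex Gaussian, in total variation, once the gates have connected the $n$ qubits $O(\log n)$ times. Nothing else is assumed about the geometry. The histogram of the amplitudes of one typical circuit has the same limit. We adapt the interpolation method of Nourdin, Nualart and Peccati [\emph{Ann. Probab.} \textbf{44} (2016) 1--41] to reduce the problem to a fourth moment, which we estimate by a random-cluster representation. This estimate proves the anticoncentration conjecture of Dalzell, Hunter-Jones and Brand\~ao for deterministic and for i.i.d.\ architectures. As an application, we prove the conjecture of Aaronson and Chen on heavy outputs.
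\end{abstract}

\maketitle

\section{Introduction and overview}

If $\psi$ is a uniform unit vector of $\C^N$ and $N$ is large, the coordinates $\sqrt N\psi_x$ are close to standard complex Gaussian variables, and the numbers $N|\psi_x|^2$ are close to exponential ones. This is the \emph{Porter--Thomas law} \cite{PT}. It is expected to hold, with $N=2^n$, for the state prepared by a random circuit on $n$ qubits, long before that state is uniformly distributed. Cross-entropy and heavy-output tests of quantum processors are calibrated on this expectation \cite{AC,Ar,Bo}. The circuits used in experiments are shallow, so one would like to know how many gates the law requires.

The usual rigorous approach is to match the first $k$ moments of the uniform law, that is, to show that the circuit is an approximate $k$-design, and to let $k\to\infty$. For fixed $k$, depth $O(n)$ suffices on a line \cite{BHH}, and depth $O(\sqrt n)$ suffices for a particular arrangement of gates on the square grid \cite{HM}. General architectures are treated in \cite{Bel}. Depth $O(\log n)$ is reached in \cite{LL,SHH}, for circuits organized in specially chosen blocks.

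More is known about the single number $Z=E|\sqrt N\psi_x|^4$, whose Gaussian value is $2$. A circuit is said to \emph{anticoncentrate} when $Z$ is close to $2$, or at least bounded. This takes $O(n\log n)$ gates in dimension one \cite{BCG,DHB} and on the complete graph \cite{DHB}. For general regularly connected architectures, which include the square grid, Dalzell, Hunter-Jones and Brand\~ao \cite{DHB} obtained the bound $O(n^2)$ and conjectured $O(n\log n)$. Numerical support is given in \cite{BAC}. Anticoncentration implies that $\psi$ is an approximate $2$-design \cite{HHRH}, which is again a statement about fourth moments of amplitudes.

A third question concerns one fixed circuit. Let $H$ be the total probability of the more likely half of its outputs. Aaronson and Chen \cite{AC} showed that $E[H]\ge5/8$. They conjectured that, for at least $n^2$ randomly placed gates on the square grid and every $\gamma>0$,
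\begin{equation}\label{ac}
P\Bigl(H<\frac{1+\log2}{2}-\gamma\Bigr)\le e^{-\Omega(n)} .
\end{equation}
Nietner et al.\ \cite{Ni} proved a variant for one-dimensional circuits of linear depth: with exponentially high probability, the output law stays a constant distance from uniform. To reach the sharp constant in \eqref{ac} through designs, one needs $C_\gamma n^2$ gates, with $C_\gamma\to\infty$ as $\gamma\to0$.

In this paper we answer the three questions. Say that a circuit has $t$ \emph{connections} if its list of gates can be cut into $t$ consecutive pieces, each forming a connected graph on the $n$ qubits. Theorem~\ref{main} states that, for $t\ge17\log n$ and a standard complex Gaussian variable $\eta$,
\[
Z\le2+\frac2n,\qquad d_{\rm TV}\bigl(\sqrt N\psi_x,\eta\bigr)\le\sqrt{\frac3n},
\]
and that the empirical law of the $N$ amplitudes is close to that of $\eta$ with high probability. This covers brickwork circuits of depth $O(\log n)$ in every fixed dimension. The order is optimal, since the Porter--Thomas law fails at depth $o(\log n)$ \cite{De}. Theorem~\ref{heavy} proves \eqref{ac}, in a two-sided form that extends down to $O(n\log n)$ gates. To our knowledge these results are new, and the Porter--Thomas law at depth $O(\log n)$ is new even for the one-dimensional qubit brickwork.

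There are two main obstacles.
\begin{itemize}
\item Moments of order higher than four expand into sums with signs, which are hard to control at small depth. On the other hand, four moments do not by themselves identify the law. Random Clifford gates give the same $Z$ as Haar gates, and for them $N|\psi_x|^2$ is always zero or a power of two.
\item The number $Z$ is the partition function of a spin system on the graph of the circuit, multiplied by a factor exponential in $n$. For a general graph no exact solution is available, and an estimate that loses a constant per qubit is useless at logarithmic depth.
\end{itemize}

For the first obstacle we use the idea of Nourdin, Nualart and Peccati \cite{NNP}. They write a random variable as a divergence, $F=\delta(u)$, interpolate between $F$ and a Gaussian mixture $S\eta$, and integrate by parts. The error is governed by $\langle u,DF\rangle-S^2$, and by the derivatives in the direction $u$ of $S^2$ and of the variable against which stability is tested. We take $D$ to be the derivative along rotations of single output qubits. Then $\langle u,DF\rangle$ is an average of neighboring output probabilities, so its variance involves only fourth moments. The stability term yields our results on a fixed circuit, including \eqref{ac}. A random $S$ describes circuits that are slightly too shallow for the Porter--Thomas law (Theorem~\ref{mix}). The rotation invariance of the last gate was already used in \cite{AC}, and normal approximation of Laplace eigenfunctions through their gradients is due to Meckes \cite{Me}.

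For the second obstacle we start from the random walk representation of $Z$ in \cite{DHB} and condition on the direction in which each gate copies a spin. What remains is a ferromagnetic Ising model, to which the Fortuin--Kasteleyn expansion \cite{FK} applies.

Section~\ref{s2} introduces the model and the differential operators. Section~\ref{s3} bounds the distance to Gaussian laws and their mixtures in terms of fourth moments. Section~\ref{s4} estimates these moments for general architectures, and Section~\ref{s5} treats heavy outputs. Three auxiliary lemmas are proved in the Appendix.

\section{Random circuits and integration by parts}\label{s2}

\subsection{Elements of random circuits}

Throughout, $n\ge3$, $N=2^n$ and $[n]=\{1,\dots,n\}$. Vectors of $(\C^2)^{\otimes n}$ are indexed by $x\in\{0,1\}^n$. We write $\av_x=N^{-1}\sum_x$, and $x\oplus i$ is $x$ with its $i$th bit changed.

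An \emph{architecture} is a sequence $e_1,\dots,e_m$ of two-element subsets of $[n]$. The associated random state is
\[
\psi=U_m\cdots U_1(\phi_1\otimes\cdots\otimes\phi_n).
\]
Here $U_k$ is Haar distributed on $U(4)$ and acts on the qubits in $e_k$, the $\phi_i$ are uniform unit vectors of $\C^2$, and all of these are independent. The architecture may be random, in which case it is sampled first. If every qubit meets a gate, the $\phi_i$ are absorbed by the gates, and $\psi$ has the law of $U_m\cdots U_1|0\cdots0\rangle$. Since the last gate on qubit $i$, or else $\phi_i$, absorbs any unitary on that qubit,
\begin{equation}\label{inv}
\text{the law of $\psi$ is invariant under }U(2)^{\otimes n}.
\end{equation}
Put
\[
F=\sqrt N\psi,\qquad p_x=|F_x|^2,\qquad Z=E[p_x^2].
\]
Then $\av_xp_x=1$, and $Z$ does not depend on $x$.

For $A\subset[n]$, let $\Sw_A$ act on two copies of $(\C^2)^{\otimes n}$ by exchanging the two copies of each qubit in $A$. We say that $A$ \emph{splits} a set $W$ if $A\cap W$ is neither empty nor equal to $W$. The following representation is standard; see \cite{DHB}.

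\begin{lemma}\label{weights}
One has $E[(FF^*)^{\otimes2}]=\sum_Aw_A\Sw_A$, where
\[
w_A=w_{A^c}\ge0,\qquad \sum_Aw_A2^{-|A|}=1 .
\]
Before any gate is applied, $w_A=(2/3)^n$. A gate on $e$ fixes $\Sw_A$ if $A$ does not split $e$, and otherwise acts by
\begin{equation}\label{rule}
\Sw_A\longmapsto\tfrac25\bigl(\Sw_{A\cup e}+\Sw_{A\setminus e}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a Haar unitary $U$, the operator $E[U^{\otimes2}O\,U^{*\otimes2}]$ is the linear combination of the identity $I$ and the exchange $\Sw$ that has the same traces as $O$ against $I$ and $\Sw$. In dimension $2$ this gives $E[(\phi_i\phi_i^*)^{\otimes2}]=(I+\Sw)/6$. In dimension $4$ it gives \eqref{rule}. The rule preserves positivity and the symmetry $A\mapsto A^c$. Taking traces gives the normalization.
\end{proof}

In particular,
\begin{equation}\label{pp}
E[p_xp_y]=\sum_Aw_A\one\{x=y\text{ on }A\},\qquad Z=\sum_Aw_A,\qquad w_\emptyset=w_{[n]}\le1 .
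\end{equation}
All our bounds are expressed through
\[
\varepsilon=\sum_{A\ne\emptyset,[n]}w_A .
\]
By \eqref{rule}, appending a gate increases neither $\varepsilon$ nor $Z$.

For nonempty $W\subset[n]$ and for $B\subset[n]$, set
\[
\Gamma^W_x=\frac1{|W|}\sum_{i\in W}p_{x\oplus i},\qquad
V^W_x=2^{-|W|}\!\!\sum_{y=x\text{ off }W}\!\!p_y,\qquad
\hat p(B)=\av_x\,p_x(-1)^{\sum_{i\in B}x_i}.
\]
We abbreviate $\Gamma_x=\Gamma_x^{[n]}$. Note that $V_x^{[n]}=1$.

\begin{lemma}\label{second}
\textup{(a)} $Z\le2+\varepsilon$ and $\varepsilon\le4(Z-2)+8/N$.

\textup{(b)} One has
\[
E\bigl[(\Gamma_x^W-V_x^W)^2\bigr]\le\sum_{A\text{ splits }W}w_A+\frac1{|W|}\sum_{A\supset W}w_A .
\]
In particular, $E[(\Gamma_x-1)^2]\le\varepsilon+1/n$.

\textup{(c)} For any family $\mathcal B$ of nonempty sets, $E\sum_{B\in\mathcal B}\hat p(B)^2\le\varepsilon+|\mathcal B|/N$.
\end{lemma}

\begin{proof}
(a) The first bound follows from \eqref{pp}. By symmetry and normalization,
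\[
Z-2=\sum_Aw_A\bigl(1-2^{-|A|}-2^{-|A^c|}\bigr)\ge\frac\varepsilon4-\frac2N .
\]

(b) Write $\Gamma_x^W-V_x^W=\sum_y(\mu(y)-\nu(y))p_y$, where $\mu$ is uniform on $\{x\oplus i:i\in W\}$ and $\nu$ is uniform on $\{y:y=x\text{ off }W\}$. By \eqref{pp}, the second moment equals $\sum_Aw_A\|\mu_A-\nu_A\|_{\ell^2}^2$, where $\mu_A,\nu_A$ are the marginals on the coordinates in $A$. These marginals coincide if $A\cap W=\emptyset$. In general $\nu_A$ is uniform on a set containing the support of $\mu_A$, so that $\|\mu_A-\nu_A\|^2\le\|\mu_A\|^2\le1$. If $A\supset W$, then $\|\mu_A\|^2=1/|W|$.

(c) By \eqref{pp}, $E[\hat p(B)^2]=\sum_{A\supset B}w_A2^{-|A|}$. Sum over $B\in\mathcal B$, treating $A=[n]$ separately.
\end{proof}

\subsection{Malliavin operators}

For $i\in[n]$, let $\sigma_{i,1},\sigma_{i,2}$ be the Pauli operators
\[
(\sigma_{i,1}F)_x=F_{x\oplus i},\qquad(\sigma_{i,2}F)_x=-\ii(-1)^{x_i}F_{x\oplus i}.
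\]
For $\alpha\in[n]\times\{1,2\}$ and $C^1$ functions $G$, $u_\alpha$ of $F$, define
\[
D_\alpha G=\frac{d}{ds}\Big|_{s=0}G(e^{\ii s\sigma_\alpha}F),\qquad
\delta(u)=-\sum_\alpha D_\alpha u_\alpha,\qquad
\langle u,DG\rangle=\sum_\alpha u_\alpha D_\alpha G .
\]
By \eqref{inv}, $E[D_\alpha G]=0$. Hence $E[G\delta(u)]=E\langle u,DG\rangle$.

Since $\sigma_\alpha^2=I$, we have $D_\alpha^2F_x=-F_x$. Thus, for every nonempty $W\subset[n]$,
\begin{equation}\label{u}
F_x=\delta(u),\qquad u_{i,a}=\frac{\one\{i\in W\}}{2|W|}\,D_{i,a}F_x .
\end{equation}
Identify $\C$ with $\R^2$, and denote the real scalar product by a dot. The vectors $D_{i,1}F_x=\ii F_{x\oplus i}$ and $D_{i,2}F_x=(-1)^{x_i}F_{x\oplus i}$ are orthogonal, and both have squared length $p_{x\oplus i}$. For a $C^1$ vector field $b$ on $\R^2$ and a real $G$, duality and the chain rule therefore give
\begin{equation}\label{ibp}
E\bigl[G\,F_x\cdot b(F_x)\bigr]=\tfrac12E\bigl[G\,\Gamma_x^W\dv b(F_x)\bigr]+E\bigl[b(F_x)\cdot\langle u,DG\rangle\bigr].
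\end{equation}
The field $b$ may also depend on a function of $F$ that is invariant under one-qubit unitaries on $W$, because such a function is constant along the flows used.

\subsection{Distances and stability}

We denote by $\eta$ a standard complex Gaussian variable, with $E|\eta|^2=1$, independent of the circuit. The distances $d_{\rm W}(X,Y)$ and $d_{\rm TV}(X,Y)$ are the suprema of $|E\varphi(X)-E\varphi(Y)|$ over $1$-Lipschitz and over $[0,1]$-valued functions $\varphi$, respectively. For $\varphi:\C\to\R$, put
\[
\Phi(\varphi)=\av_x\varphi(F_x)-E\varphi(\eta).
\]
If $\mathbf x$ is an independent uniform string, then $E[G(\varphi(F_{\mathbf x})-\varphi(\eta))]=E[G\,\Phi(\varphi)]$ for every bounded function $G$ of the circuit. So convergence of the histogram of a typical circuit is a form of stable convergence of $F_{\mathbf x}$.

\section{Quantitative stable convergence of the amplitudes}\label{s3}

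The results of this section hold for every architecture, deterministic or random.

\subsection{An interpolation formula}

\begin{prop}\label{interp}
Fix $x$ and $W$, and let $u$ be given by \eqref{u}. Let $S>0$ be a continuous function of $F$, invariant under one-qubit unitaries on $W$. Let $\varphi:\C\to\R$ be $1$-Lipschitz and $C^2$, with bounded second derivatives. There is a function $f$ on $\C$, depending only on $\varphi$ and $S$, such that $|\nabla f|\le1$, $|\Delta f|\le2/S$ and, for every real $C^1$ function $G$ of $F$,
\begin{equation}\label{stable}
E\bigl[G\,(\varphi(F_x)-\varphi(S\eta))\bigr]
=\tfrac12E\bigl[G\,(\Gamma_x^W-S^2)\Delta f(F_x)\bigr]+E\bigl[\nabla f(F_x)\cdot\langle u,DG\rangle\bigr].
\end{equation}
\end{prop}

\begin{proof}
For $s\in[0,1]$, let $f_s(z)=E_\eta\,\varphi(\sqrt s\,z+\sqrt{1-s}\,S\eta)$, where $E_\eta$ integrates over $\eta$ only. Gaussian integration by parts gives, for $0<s<1$,
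\[
\partial_sf_s=\frac1{2s}\Bigl(z\cdot\nabla f_s-\frac{S^2}2\Delta f_s\Bigr),\qquad
\Delta f_s=\frac{2s}{S\sqrt{1-s}}\,E_\eta\bigl[\eta\cdot\nabla\varphi(\sqrt s\,z+\sqrt{1-s}\,S\eta)\bigr].
\]
Moreover $|\nabla f_s|\le\sqrt s$ and $\nabla^2f_s=O(s)$. Hence
\[
f(z)=\int_0^1\bigl(f_s(z)-f_s(0)\bigr)\frac{ds}{2s}
\]
is $C^2$ and satisfies the two stated bounds. Integrating the first identity in $s$, we get
\[
\varphi(z)-E_\eta\varphi(S\eta)=z\cdot\nabla f(z)-\frac{S^2}2\Delta f(z).
\]
Take $z=F_x$, multiply by $G$, and apply \eqref{ibp} with $b=\nabla f$.
\end{proof}

\begin{cor}\label{wass}
For every nonempty $W$,
\[
d_{\rm W}\bigl(F_x,\sqrt{V_x^W}\,\eta\bigr)\le3\bigl(E|\Gamma_x^W-V_x^W|\bigr)^{1/2}.
\]
\end{cor}

\begin{proof}
The variable $V_x^W$ is invariant under unitaries on $W$. Apply \eqref{stable} with $G=1$ and $S^2=V_x^W+a$, where $a>0$. Lipschitz functions are uniform limits of their mollifications, and $|S-\sqrt{V_x^W}|\le\sqrt a$. The distance is therefore at most $2\sqrt a+a^{-1/2}E|\Gamma_x^W-V_x^W|$. Optimize in $a$.
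\end{proof}

\begin{rem}
Formula \eqref{stable} is the analogue of \cite[Proposition~3.1]{NNP}. The term $\langle u,DS^2\rangle$ that appears there vanishes here, by the choice of $u$.
\end{rem}

\subsection{Total variation distance}

\begin{theorem}\label{tv}
For every $x$,
\[
d_{\rm TV}(F_x,\eta)\le\sqrt{\varepsilon+1/n}.
\]
In particular, if $n\to\infty$ and $E|F_x|^4\to2$, then $F_x\to\eta$ in total variation.
\end{theorem}

\begin{proof}
Both laws are rotation invariant, so it suffices to compare $p_x$ with the exponential variable $|\eta|^2$. We use Stein's equation for the exponential law; see \cite{CFR}. For smooth, compactly supported $g:[0,\infty)\to[0,1]$, put
\[
h(r)=Eg(|\eta|^2)-\int_0^\infty g(r+s)e^{-s}\,ds .
\]
Then $h(0)=0$ and $h'(r)=g(r)-\int_0^\infty g(r+s)e^{-s}ds$. Thus $|h'|\le1$ and $h'-h=g-Eg(|\eta|^2)$.

The field $b(z)=z\,h(|z|^2)/|z|^2$ is smooth, with $z\cdot b(z)=h(|z|^2)$ and $\dv b(z)=2h'(|z|^2)$. Formula \eqref{ibp} with $G=1$ and $W=[n]$ becomes $E[h(p_x)]=E[\Gamma_xh'(p_x)]$. Therefore
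\[
\bigl|Eg(p_x)-Eg(|\eta|^2)\bigr|=\bigl|E[(1-\Gamma_x)h'(p_x)]\bigr|\le E|\Gamma_x-1| .
\]
Such functions $g$ determine the total variation distance. Conclude with Lemma~\ref{second}(b) and (a).
\end{proof}

This is a fourth moment theorem in the sense of \cite{NP}. It uses the continuous symmetry \eqref{inv}, which Clifford circuits lack.

\subsection{The histogram of a fixed circuit}

We now use the second term of \eqref{stable}. Put $\Psi=\av_xp_x^2$, so that $E[\Psi]=Z$.

\begin{theorem}\label{hist}
Assume $\varepsilon\le1$, and let $\varphi:\C\to\R$ be $1$-Lipschitz. Then
\begin{equation}\label{l2}
E[\Phi(\varphi)^2]\le\varepsilon+6/n .
\end{equation}
Moreover, for every $\gamma\in(0,1)$ there are $C,c>0$, depending only on $\gamma$, such that
\begin{equation}\label{tail}
P\bigl(|\Phi(\varphi)|>\gamma\bigr)\le Cn\bigl(\varepsilon+P(\Psi>3)+e^{-cn}\bigr).
\end{equation}
\end{theorem}

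\begin{proof}
By mollification we may assume that $\varphi$ is as in Proposition~\ref{interp}. Write $\Phi=\Phi(\varphi)$.

\emph{Step 1: a gradient bound.} Let $\Lambda$ be the largest eigenvalue of the $2n\times2n$ Gram matrix $(\operatorname{Re}\langle\sigma_\alpha\psi,\sigma_\beta\psi\rangle)_{\alpha,\beta}$. If $g$ is $C^1$ with $|\nabla g|\le1$, and $(c_\alpha)$ is a real unit vector, then by Cauchy--Schwarz
\[
\Bigl|\sum_\alpha c_\alpha D_\alpha\Phi(g)\Bigr|
=\Bigl|\av_x\nabla g(F_x)\cdot\ii\sum_\alpha c_\alpha(\sigma_\alpha F)_x\Bigr|
\le\Bigl\|\sum_\alpha c_\alpha\sigma_\alpha\psi\Bigr\|\le\sqrt\Lambda .
\]
Consequently,
\begin{equation}\label{bessel}
\sum_\alpha\bigl(D_\alpha\Phi(g)\bigr)^2\le\Lambda .
\end{equation}
The Gram matrix has unit diagonal, so $1\le\Lambda\le2n$. Its entry indexed by $(i,1),(i,2)$ vanishes, since these two operators anticommute. For $i\ne j$, the entry indexed by $(i,a),(j,b)$ has the law of $\hat p(\{i,j\})$, by \eqref{inv}. Bounding the operator norm of the off-diagonal part by its Hilbert--Schmidt norm and using Lemma~\ref{second}(c), we obtain
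\begin{equation}\label{lam}
E[(\Lambda-1)^2]\le8\varepsilon+4n^2/N .
\end{equation}
In particular $E[\Lambda]\le5$.

\emph{Step 2: proof of \eqref{l2}.} Let $\chi$ be nondecreasing and $C^1$. Apply \eqref{stable} with $W=[n]$, $S=1$ and $G=\chi(\Phi)$, and average over $x$. The last term becomes
\[
\frac1{2n}E\Bigl[\chi'(\Phi)\sum_\alpha D_\alpha\Phi(f)\,D_\alpha\Phi(\varphi)\Bigr].
\]
With $R=\av_x|\Gamma_x-1|$, the bound \eqref{bessel} gives
\begin{equation}\label{key}
E[\Phi\chi(\Phi)]\le E\bigl[R\,|\chi(\Phi)|\bigr]+\frac1{2n}E[\Lambda\chi'(\Phi)].
\end{equation}
Take $\chi(y)=y$ and use $R|\Phi|\le(R^2+\Phi^2)/2$. Then $E[\Phi^2]\le E[R^2]+E[\Lambda]/n$, and \eqref{l2} follows from Lemma~\ref{second}(b).

\emph{Step 3: proof of \eqref{tail}.} We use an exponential test function, as in \cite{Ch}, but keep it bounded. Let $\lambda=n\gamma/8$ and $\chi(y)=(1+e^{-\lambda(y-\gamma)})^{-1}$. Since $\chi'\le\lambda\chi$, \eqref{key} implies
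\[
E[X\chi(\Phi)]\le0,\qquad X=\Phi-R-\frac{\lambda\Lambda}{2n}.
\]
Let $\mathcal G=\{R\le\gamma/8,\ \Lambda\le2\}$. On $\mathcal G\cap\{\Phi\ge\gamma/2\}$ we have $X\ge\gamma/4$. Everywhere $X\ge-4-\lambda\ge-2n$, because $|\Phi|\le2$ and $R\le2$. Also $\chi\ge1/2$ on $[\gamma,\infty)$, and $\chi\le e^{-\lambda\gamma/2}$ on $(-\infty,\gamma/2]$. Hence
\[
\frac\gamma8\,P(\mathcal G,\ \Phi\ge\gamma)\le2n\bigl(P(\mathcal G^c)+e^{-n\gamma^2/16}\bigr),
\]
and the same holds for $-\Phi$.

It remains to bound $P(\mathcal G^c)$. The event $\{\Lambda>2\}$ is handled by \eqref{lam}. For $R$, put $\beta=\gamma/16$. By Parseval's identity on $\{0,1\}^n$,
\[
R^2\le\sum_{B\ne\emptyset}\Bigl(1-\frac{2|B|}n\Bigr)^2\hat p(B)^2\le\beta^2\Psi+Y,
\]
where $Y$ is the sum of $\hat p(B)^2$ over the nonempty $B$ with $|1-2|B|/n|>\beta$. Lemma~\ref{second}(c) and Hoeffding's inequality give $E[Y]\le\varepsilon+2e^{-n\beta^2/2}$. If $\Psi\le3$ and $Y\le\beta^2$, then $R\le\gamma/8$. Markov's inequality for $Y$ completes the proof.
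\end{proof}

\section{Bounds for general architectures}\label{s4}

\subsection{A general statement}

It remains to estimate $\varepsilon$. We allow gates to be deleted at random, so that one statement covers both deterministic and random architectures.

\begin{theorem}\label{fk}
Consider a deterministic architecture with $t$ connections. Let $0<r\le1$, and retain the gates independently, the $k$th one with probability $r_k\in[r,1]$. Put
\[
\theta=n\Bigl(1-\frac r{10-r}\Bigr)^t .
\]
If $\theta\le1$, the resulting circuit satisfies $\varepsilon\le2\theta$.
\end{theorem}

We draw the consequences first, and give the proof in Section~\ref{pf}.

\subsection{Case of a deterministic architecture}

Take $r=1$ in Theorem~\ref{fk}. Together with Lemma~\ref{second}(a) and Theorems~\ref{tv} and~\ref{hist}, this yields our main result.

\begin{theorem}\label{main}
Consider any deterministic architecture with $t$ connections, and suppose that $\varepsilon_t:=2n(8/9)^t\le1$. Then, for every $x$ and every $1$-Lipschitz $\varphi$,
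\[
Z\le2+\varepsilon_t,\qquad
d_{\rm TV}(F_x,\eta)\le\sqrt{\varepsil_t+1/n},\qquad
E[\Phi(\varphi)^2]\le\varepsilon_t+6/n .
\]
If $t\ge17\log n$, then $\varepsilon_t\le2/n$.
\end{theorem}

A deterministic architecture is regularly connected in the sense of \cite{DHB} when every $hn$ consecutive gates form a connected graph, for a constant $h$. The first inequality is thus the conjectured $O(n\log n)$ bound for such architectures. A brickwork circuit on the square grid makes one connection every four layers.

\subsection{Case of independent pairs}

\begin{cor}\label{iid}
Let $\nu$ be a law on pairs such that $\nu\{e:A\text{ splits }e\}\ge\kappa>0$ for every $A\ne\emptyset,[n]$. Consider an arbitrary architecture followed by $m$ independent pairs of law $\nu$. If $ne^{-\kappa m/20}<1$, then
\[
\varepsilon\le4ne^{-\kappa m/20}.
\]
\end{cor}

\begin{proof}
Condition on the initial architecture. By continuity, we may assume that $\nu$ is uniform on the edges of a multigraph with $M$ edges, and that $\kappa M/2$ is an integer. Every $2k$-edge-connected multigraph contains $k$ edge-disjoint spanning trees \cite{NW}. The $M$ edges can therefore be listed so as to form $\kappa M/2$ connections.

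After the initial gates, repeat this list $j$ times, and retain each new gate with probability $r=m/(Mj)$. Theorem~\ref{fk} gives $\varepsilon\le2ne^{-\kappa m/20}$. As $j\to\infty$, the retained sequence converges in law to a sequence of independent pairs of law $\nu$, of Poisson length with mean $m$. The bound passes to the limit, because $\varepsilon\le(4/3)^n$ for every sequence. Finally, appending gates does not increase $\varepsilon$, and the Poisson length is at most $m$ with probability at least $1/2$.
\end{proof}

Regular connectivity corresponds here to $\kappa\ge c/n$. In that case $O(n\log n)$ gates again suffice, both for anticoncentration and for the Porter--Thomas law.

\begin{rem}
We do not claim that the constants are optimal. Where the precise anticoncentration threshold is known, as in \cite{DHB}, Lemma~\ref{second}(a) and Section~\ref{s3} give the Porter--Thomas law as soon as $Z\to2$.
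\end{rem}

\subsection{Case of a bounded fourth moment}

At slightly smaller depths, $Z$ is bounded but need not tend to $2$. For one-dimensional circuits in this regime, Christopoulos, Chan and De Luca \cite{CCD} predict that $p_x$ becomes an exponential variable times an independent factor. We prove this factorization for every geometry of bounded degree. We do not identify the law of the second factor.

\begin{theorem}\label{mix}
Consider a circuit with $Z\le K$, followed by a deterministic connection whose graph has degrees at most $d$. There is a set $W$ such that the final amplitudes satisfy
\[
d_{\rm W}\bigl(F_x,\sqrt{V_x^W}\,\eta\bigr)\le C_dK^{1/4}n^{-1/8}.
\]
\end{theorem}

\begin{proof}
Read \eqref{rule} as a Markov chain on sets: when $A$ splits a gate, one of the two sites, chosen uniformly, changes its membership, and the weight is multiplied by $4/5$. Suppose that $k$ changes occur during the last connection. An edge of that connection which is split by the final set has an endpoint that changed, since otherwise its own gate would have caused a change. So the number $|\partial A|$ of such edges is at most $dk$, and
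\[
\sum_Aw_A|\partial A|\le dK\max_kk(4/5)^k\le2dK .
\]
Let $a=\lceil\sqrt n\,\rceil$. By Lemma~\ref{tree}, the graph contains at least $n/(2da)$ disjoint connected sets of size $a$. If $A$ splits one of them, it splits an edge inside it. One of these sets, $W$, therefore satisfies $\sum_{A\text{ splits }W}w_A\le4d^2Ka/n$. Lemma~\ref{second}(b) gives $E[(\Gamma_x^W-V_x^W)^2]\le C_dK/\sqrt n$, and Corollary~\ref{wass} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{fk}}\label{pf}

\emph{Step 1: an Ising model.} Put $s_k=r_k/5$. After averaging over its possible deletion, the gate on $e_k=\{i,j\}$ fixes $\Sw_A$ if $A$ does not split $e_k$. Otherwise it sends $\Sw_A$ to
\[
(1-r_k)\Sw_A+\tfrac25r_k\Sw_{A\cup e_k}+\tfrac25r_k\Sw_{A\setminus e_k},
\]
and these coefficients add up to $1-s_k$.

Choose independent instructions $\xi_1,\dots,\xi_m$. The instruction $\xi_k$ is ``do nothing'', ``copy site $i$ to site $j$'' or ``copy site $j$ to site $i$'', with probabilities proportional to $1-r_k$, $2r_k/5$ and $2r_k/5$. Start from the labels $a_0(i)=i$, and let $a_k(i)$ be the label at site $i$ after $k$ instructions. To the gate $e_k=\{i,j\}$ associate the edge
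\[
\tilde e_k=\{a_{k-1}(i),a_{k-1}(j)\},
\]
which may be a loop. These edges form a multigraph on $[n]$ that depends only on $\xi$.

Encode the initial set by $\zeta\in\{0,1\}^n$. After $k$ instructions it has become $\zeta\circ a_k$. The current set splits $e_k$ exactly when $\zeta$ is not constant on $\tilde e_k$. Hence
\begin{equation}\label{ising}
w_A=\Bigl(\frac23\Bigr)^nE_\xi\sum_\zeta\one\{\zeta\circ a_m=\one_A\}\prod_{k=1}^m\bigl(1-s_k+s_k\one\{\zeta\text{ is constant on }\tilde e_k\}\bigr).
\end{equation}

\emph{Step 2: the random-cluster expansion.} Expand the product in \eqref{ising} by declaring each $\tilde e_k$ open with probability $s_k$, independently. Call the resulting configuration $\omega$. The sum is then restricted to the $\zeta$ that are constant on each open cluster. Let $c(\omega)$ be the number of clusters, and let $L$ be the number of clusters that meet $a_m([n])$. Of the $2^{c(\omega)}$ admissible $\zeta$, a fraction $2^{1-L}$ make $\zeta\circ a_m$ constant. Thus
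\[
Z=\Bigl(\frac23\Bigr)^nE\bigl[2^{c(\omega)}\bigr],\qquad
\varepsilon=\Bigl(\frac23\Bigr)^nE\bigl[2^{c(\omega)}(1-2^{1-L})\bigr].
\]
Let $\widetilde P$ be the law of $(\xi,\omega)$ reweighted by $2^{c(\omega)}$. As $1-2^{1-L}\le(L-1)/2$,
\begin{equation}\label{ratio}
\varepsilon\le\tfrac12Z\,\widetilde E[L-1].
\end{equation}
Opening one edge lowers $c(\omega)$ by at most one. Under $\widetilde P$, given $\xi$ and the states of all other edges, $\tilde e_k$ is therefore open with probability at least
\begin{equation}\label{open}
\frac{s_k}{s_k+2(1-s_k)}\ge\frac r{10-r}.
\end{equation}
By averaging, the same bound holds given $\xi$ and the states of any subset of the other edges.

\emph{Step 3: each connection merges a fixed fraction of the clusters.} Let the $\ell$th connection end at gate $k_\ell$, with $k_0=0$. Consider the clusters formed by the open edges among $\tilde e_1,\dots,\tilde e_{k_\ell}$. Call such a cluster \emph{alive} if it meets $a_{k_\ell}([n])$, and let $L_\ell$ be the number of alive clusters. Then $L_0=n$ and $L_t=L$.

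Condition on $\xi$ and on the states of the first $k_{\ell-1}$ edges. The sets $a_k([n])$ decrease, so the edges $\tilde e_k$ with $k_{\ell-1}<k\le k_\ell$ have their endpoints in the $L_{\ell-1}$ alive clusters. We claim that they join these clusters into a connected graph.

Indeed, suppose that $\zeta$ is constant on each alive cluster and on each of these edges. Then no instruction of the $\ell$th connection changes $\zeta\circ a_k$, and this configuration is constant on every pair $e_k$ of the connection. These pairs form a connected graph on $[n]$, so $\zeta\circ a_{k_{\ell-1}}$ is constant. Thus $\zeta$ takes the same value on all alive clusters, which proves the claim.

Choose a spanning tree of this graph of clusters. It has $L_{\ell-1}-1$ edges, and $L_\ell-1$ is at most the number of them that are closed. By \eqref{open},
\[
\widetilde E[L_\ell-1]\le\Bigl(1-\frac r{10-r}\Bigr)\widetilde E[L_{\ell-1}-1].
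\]
So $\widetilde E[L-1]\le\theta$. Now \eqref{ratio} and $Z\le2+\varepsilon$ give $\varepsilon\le\theta+\theta\varepsilon/2$. As $\theta\le1$, we conclude that $\varepsilon\le2\theta$. \qed

\section{Application to heavy outputs}\label{s5}

The heavy-output probability of the circuit is
\[
H=\max\Bigl\{\sum_{x\in\mathcal X}|\psi_x|^2:\ \mathcal X\subset\{0,1\}^n,\ |\mathcal X|=N/2\Bigr\}.
\]
For every $s\ge0$ we have $H\le s/2+\av_x(p_x-s)_+$. Equality holds when $s$ is the $(N/2)$th largest of the $p_x$, which is at most $2$. With $\varphi_s(z)=\min(|z|^2,s)$, it follows that
\begin{equation}\label{H}
H=\min_{0\le s\le2}\Bigl\{\frac s2+e^{-s}-\Phi(\varphi_s)\Bigr\},
\qquad\text{while}\qquad
\min_{0\le s\le2}\Bigl\{\frac s2+e^{-s}\Bigr\}=\frac{1+\log2}2 .
\end{equation}
The functions $\varphi_s$ are $3$-Lipschitz, and $s\mapsto\Phi(\varphi_s)$ is $1$-Lipschitz. Using a finite grid of values of $s$, \eqref{l2} shows that $H\to(1+\log2)/2$ in probability whenever $n\to\infty$ and $\varepsilon\to0$. For randomly placed gates we obtain an exponential bound.

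\begin{theorem}\label{heavy}
Fix $d\ge2$ and $\gamma\in(0,1)$. There are $C,c>0$, depending only on $d$ and $\gamma$, with the following property. Take a connected graph on $[n]$ with degrees at most $d$. Consider an arbitrary architecture followed by $m\ge Cn\log n$ independent uniform edges of this graph. Then
\[
P\Bigl(\Bigl|H-\frac{1+\log2}2\Bigr|>\gamma\Bigr)\le Ce^{-c\min(n,\,m/n)} .
\]
The same bound holds for $P(|\Phi(\varphi)|>\gamma)$, for every $1$-Lipschitz $\varphi$.
\end{theorem}

The ensemble of \cite{AC} consists of $n$ initial gates that touch every qubit, followed by independent uniform edges of the square grid. With at least $n^2$ gates in all, we have $m\ge n^2/2$. So the theorem proves \eqref{ac}.

\begin{proof}
We may assume that $n$ is large. Put $\ell=\min(n,m/n)$. Corollary~\ref{iid}, with $\kappa=2/(dn)$, gives $\varepsilon\le e^{-\ell/(20d)}$ if $C$ is large. We shall prove that
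\begin{equation}\label{psi}
P(\Psi>3)\le C_1e^{-c_1\ell},
\end{equation}
with constants depending only on $d$. The theorem then follows from \eqref{tail} and \eqref{H}, since the factor $n$ in \eqref{tail} is absorbed by taking $C$ large.

\emph{Step 1: Haar blocks at the end of the circuit.} Let $Q=2^{10}$ and $k=\lfloor\vartheta\ell\rfloor$, where $\vartheta=\vartheta(d)>0$ will be small. By Lemma~\ref{blocks}, there are a $\sigma$-field $\mathcal F_0$ and an event $\mathcal E\in\mathcal F_0$, with $P(\mathcal E^c)\le e^{-c_0n}$, on which
\[
\psi=(\mathsf U_1\otimes\cdots\otimes\mathsf U_k)\phi .
\]
The vector $\phi$ is $\mathcal F_0$-measurable. Given $\mathcal F_0$, the $\mathsf U_b$ are independent Haar elements of $U(Q)$ acting on disjoint blocks of ten qubits. The constant $c_0$ does not depend on $\vartheta$.

Work on $\mathcal E$. For $T\subset[k]$, let $\Psi^T=E[\Psi\mid\mathcal F_0,(\mathsf U_b)_{b\in T}]$. The Hoeffding decomposition of $\Psi$ is
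\[
\Psi=\sum_T\Psi_T,\qquad\Psi_T=\sum_{T'\subset T}(-1)^{|T\setminus T'|}\Psi^{T'} .
\]
With $z$ running over the standard basis of $\C^Q$, set
\[
M_b=Q\sum_z(\mathsf U_b^*zz^*\mathsf U_b)^{\otimes2},\qquad\text{so that}\qquad E[M_b]=\frac Q{Q+1}(I+\Sw).
\]
Given $J\subset[k]$, apply to $\phi$ only the unitaries $\mathsf U_b$ with $b\notin J$. Cut the resulting vector into slices $v_y\in(\C^Q)^{\otimes J}$, indexed by the $NQ^{-|J|}$ values $y$ of the bits outside the blocks of $J$. Put $\rho_y=v_yv_y^*$. Then $\sum_y\tr\rho_y=1$ and
\begin{equation}\label{slice}
\Psi=\frac N{Q^{|J|}}\sum_y\tr\Bigl[\rho_y^{\otimes2}\bigotimes_{b\in J}M_b\Bigr].
\end{equation}

\emph{Step 2: components with $|T|\le k/2$.} Take $J=[k]\setminus T$ and $j=|J|\ge k/2$. Averaging \eqref{slice} over the blocks of $J$ gives
\[
\Psi^T=\Bigl(\frac Q{Q+1}\Bigr)^j\sum_{B\subset J}\pi_B,\qquad
\pi_B=\frac N{Q^j}\sum_y\tr(\rho_{y,B}^2),
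\]
where $\rho_{y,B}$ is the partial trace of $\rho_y$ onto the blocks of $B$. Since $\rho_y$ has rank at most one, $\pi_B=\pi_{J\setminus B}$. Two applications of Cauchy--Schwarz give $\pi_B\ge Q^{-|B|}$. Keeping the sets with $|B|<j/2$ and their complements, we obtain the pointwise bound
\[
\Psi^T\ge2P\Bigl(\mathrm{Bin}\Bigl(j,\frac1{Q+1}\Bigr)<\frac j2\Bigr)\ge2-2\cdot2^jQ^{-j/2}\ge2-2\cdot4^{-k}.
\]
On the other hand, $E[\one_{\mathcal E}\Psi^T]\le Z\le2+\varepsilon$. The identity $|a|=a+2a_-$ now yields
\[
E\bigl[\one_{\mathcal E}|\Psi^T-2|\bigr]\le\varepsilon+2P(\mathcal E^c)+4^{1-k}.
\]
There are at most $3^k$ pairs $T'\subset T$, and constants cancel in $\Psi_T$ when $T\neq\emptyset$. Therefore
\begin{equation}\label{low}
E\Bigl[\one_{\mathcal E}\Bigl|\sum_{|T|\le k/2}\Psi_T-2\Bigr|\Bigr]\le3^k\bigl(\varepsilon+2e^{-c_0n}+4^{1-k}\bigr).
\end{equation}

\emph{Step 3: components with $|T|>k/2$.} Now take $J=T$ in \eqref{slice}. The component $\Psi_T$ is obtained by replacing each $M_b$ with $M_b-E[M_b]$, and then averaging over the unitaries outside $T$. The covariance operator of a tensor product of independent centered vectors is the tensor product of their covariance operators. Lemma~\ref{cov} thus gives, in $L^2$ of $(\mathsf U_b)_{b\in T}$,
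\[
\Bigl\|\tr\Bigl[\rho_y^{\otimes2}\bigotimes_{b\in T}(M_b-E[M_b])\Bigr]\Bigr\|_2
\le\Bigl(\frac4Q\Bigr)^{|T|/2}\|\rho_y^{\otimes2}\|_{\rm HS}=16^{-|T|}(\tr\rho_y)^2 .
\]
By Cauchy--Schwarz, $NQ^{-|T|}\sum_y(\tr\rho_y)^2\le\Psi$. Hence $E[\one_{\mathcal E}|\Psi_T|]\le16^{-|T|}Z$, and
\begin{equation}\label{high}
E\Bigl[\one_{\mathcal E}\sum_{|T|>k/2}|\Psi_T|\Bigr]\le2^k4^{-k}Z\le3\cdot2^{-k}.
\end{equation}

Choose $\vartheta$ so small that $3^k(\varepsilon+e^{-c_0n})$ decays exponentially in $\ell$. Then \eqref{low}, \eqref{high} and Markov's inequality prove \eqref{psi}.
\end{proof}

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{tree}
A connected graph with $n\ge a$ vertices and degrees at most $d$ contains at least $n/(2da)$ disjoint connected sets of $a$ vertices.
\end{lemma}

\begin{proof}
Root a spanning tree. Remove a minimal subtree, consisting of a vertex and all its descendants, with at least $a$ vertices. It has at most $1+d(a-1)\le da$ vertices and contains a connected set of size $a$. Repeat until fewer than $a$ vertices remain. The number $k\ge1$ of steps satisfies $n<kda+a\le2kda$.
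\end{proof}

\begin{lemma}\label{blocks}
In the setting of Theorem~\ref{heavy}, there is $c_0=c_0(d)>0$ such that the following holds for large $n$ and every $k\le c_0n$. On an extension of the probability space, there are a $\sigma$-field $\mathcal F_0$ and an event $\mathcal E\in\mathcal F_0$, with $P(\mathcal E^c)\le e^{-c_0n}$, on which $\psi=(\mathsf U_1\otimes\cdots\otimes\mathsf U_k)\phi$. Here $\phi$ and $k$ disjoint blocks of ten qubits are $\mathcal F_0$-measurable, and the $\mathsf U_b$ are conditionally independent Haar unitaries on these blocks.
\end{lemma}

\begin{proof}
Lemma~\ref{tree} provides at least $n/(20d)$ disjoint connected blocks of ten vertices. Fix one of them, $B$. Every element of $U(Q)$, $Q=2^{10}$, is a finite product of two-qubit unitaries \cite{Bar}. By using exchanges of qubits, these can be placed on edges of $B$.

There are countably many words in these edges. So for some word, the image of the product map $U(4)^j\to U(Q)$ has positive Haar measure. By Sard's theorem this map has a regular point. The product of Haar gates along the word therefore has a law that dominates a multiple of Haar measure on a nonempty open set. As $U(Q)$ is compact and connected, some convolution power of the indicator of that set is continuous and everywhere positive. We obtain a word $\mathbf e_B$ for which the law of the product is at least $c'$ times Haar measure, with $c'>0$. There are finitely many graphs on ten vertices, so $c'$ and a bound on the length of $\mathbf e_B$ are universal.

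Call $B$ \emph{isolated} if, among the last $n$ gates, those that touch $B$ form exactly the word $\mathbf e_B$. Suppose that the graph has $M$ edges, that $M_B$ of them touch $B$, and that $\mathbf e_B$ has length $j$. Then $B$ is isolated with probability
\[
\binom njM^{-j}\Bigl(1-\frac{M_B}M\Bigr)^{n-j}\ge c''(d)>0,
\]
because $n-1\le M\le dn/2$ and $M_B\le10d$. Changing one of the last $n$ edges affects at most four blocks. By the bounded differences inequality, a positive fraction of the blocks are isolated, outside an event of exponentially small probability.

The gates of an isolated block commute with all the other gates among the last $n$, so they can be moved to the end of the circuit. Sample their product as follows: with probability $c'$ take a Haar unitary, and otherwise use the remaining part of its law. Do this independently for the isolated blocks. By a binomial tail bound, at least $c_0n$ blocks receive a Haar unitary with probability at least $1-e^{-c_0n}$, if $c_0$ is small. Let $\mathcal E$ be this event and select the first $k$ such blocks. Let $\mathcal F_0$ be generated by all the random choices other than these $k$ Haar unitaries.
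\end{proof}

\begin{lemma}\label{cov}
Let $\mathsf U$ be Haar distributed on $U(Q)$, $Q\ge2$, and let $M=Q\sum_z(\mathsf U^*zz^*\mathsf U)^{\otimes2}$. For the Hilbert--Schmidt scalar product, the covariance operator of $M$ has norm at most $4/Q$.
\end{lemma}

\begin{proof}
The operator $M$ is supported on $\mathrm{Sym}^2\C^Q$, and its partial trace is the constant $QI$. Hence $M-E[M]$ belongs to the kernel $\mathcal K$ of the partial trace in $\mathrm{End}(\mathrm{Sym}^2\C^Q)$. This kernel is the irreducible representation of $U(Q)$ on harmonic polynomials of bidegree $(2,2)$, and
\[
\dim\mathcal K=\frac{Q^2(Q+1)^2}4-Q^2\ge\frac{Q^4}4 .
\]
The covariance operator commutes with the action of $U(Q)$, so by Schur's lemma it is scalar on $\mathcal K$. Its trace is at most $\|M\|_{\rm HS}^2=Q^3$.
\end{proof}

\end{document}
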